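\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,enumitem,float}
\usepackage[hidelinks]{hyperref}
\floatstyle{ruled}
\newfloat{algorithm}{htbp}{loa}
\floatname{algorithm}{Algorithm}
\newlist{steps}{enumerate}{1}
\setlist[steps]{label={\scriptsize\arabic*},leftmargin=2em,itemsep=1.5pt,topsep=4pt,parsep=0pt}
\newcommand{\io}[2]{\small\noindent\textbf{Input}\quad #1\par
  \noindent\textbf{Output}\quad #2\par}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\softO}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\title{Parallel Edge Coloring: Faster with $\Delta+1$ Colors,\\ Polylogarithmic with $\Delta+2$}
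\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that an $n$-vertex graph of maximum degree $\Delta$ can be edge colored with $\Delta+1$ colors deterministically in $\softO(\min\{\Delta,n/\Delta\})$ depth on polynomially many processors. This improves the $\softO(\min\{\Delta,\sqrt n\})$ bound of Giliberti, Hajiaghayi, and Yun~[arXiv~'26] in the range above $\Delta=\sqrt n$, and it places the problem in NC for dense graphs. For all degrees we obtain polylogarithmic depth with $\Delta+2$ colors using randomization, and with $\Delta+\log^{O(1)}n$ colors deterministically. Earlier algorithms of polylogarithmic depth used about $\sqrt\Delta$ additional colors or more.

The deterministic algorithm mixes missing colors until every uncolored star can be completed by one bipartite matching. The randomized algorithm builds Vizing fans of logarithmic length and steers a sparse sample of them to disjoint color pairs. The steering is arranged so that the alternating paths it meets are independent of the sample. Polylogarithmic depth with exactly $\Delta+1$ colors remains open.
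\end{abstract}

\section{Introduction}
An edge coloring is proper if no two edges with a common endpoint have the same color. By Vizing's theorem~\cite{Vizing64}, a simple graph of maximum degree $\Delta$ has such a coloring with $\Delta+1$ colors. Sequentially one can be found in near-linear randomized time~\cite{ABBCSZ-R} and in almost-linear deterministic time~\cite{ABBCSZ-D}. Much less is known about its parallel complexity.

Bipartite graphs can be colored optimally in NC~\cite{LPV81}. For general graphs, Karloff and Shmoys~\cite{KS87} reached $\Delta+1$ colors in depth polynomial in $\Delta$ and $\log n$. The exponent of $\Delta$ was lowered by Liang, Shen, and Hu~\cite{LSH96}, by Elkin and Khuzman~\cite{EK26}, and by Fineman and Mohammadi~\cite{FM26}. The best bound so far is the deterministic depth $\softO(\min\{\Delta,\sqrt n\})$ of Giliberti, Hajiaghayi, and Yun~\cite{GHY26}.\footnote{$\softO$ hides factors polylogarithmic in $n$.} It gives only $\softO(\sqrt n)$ even when $\Delta=\Omega(n)$. Membership in NC is an old open problem~\cite[Problem B.9.3]{GHR95}.

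One may instead insist on polylogarithmic depth and ask how few colors suffice. Karloff and Shmoys~\cite{KS87} gave a randomized algorithm with $\Delta+\softO(\sqrt\Delta)$ colors. Its derandomizations~\cite{BR91,MNN94} use $\Delta+\softO(\Delta^{1/2+\varepsilon})$ colors. To our knowledge, the additive term has not been brought below $\sqrt\Delta$ for general graphs of large degree.

\subsection{Contribution}
All our algorithms run on a uniform CREW PRAM with polynomially many processors. The input is a simple graph with $n$ vertices and maximum degree $\Delta$.

\begin{theorem}\label{thm:main}
A $(\Delta+1)$-edge coloring can be found deterministically in $\softO(\min\{\Delta,n/\Delta\})$ depth.
\end{theorem}

For $\Delta=n^{1/2+\varepsilon}$ the depth drops from $\softO(n^{1/2})$ to $\softO(n^{1/2-\varepsilon})$. For $\Delta\ge n/\log^{O(1)}n$ it is polylogarithmic. Theorem~\ref{thm:main} rests on the following result.

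\begin{theorem}\label{thm:nc}
An edge coloring with $\Delta+\log^{O(1)}n$ colors can be found deterministically in polylogarithmic depth.
\end{theorem}

With randomization we come within one color of Vizing's bound.

\begin{theorem}\label{thm:rnc}
A Las Vegas algorithm finds a $(\Delta+2)$-edge coloring in polylogarithmic depth with high probability. If every vertex has at most $\kappa$ neighbors of degree $\Delta$, a Las Vegas algorithm finds a $(\Delta+1)$-edge coloring in $\softO((1+\kappa)^3)$ depth with high probability.
\end{theorem}

These results stop short of the statement one would most like, namely polylogarithmic depth with $\Delta+1$ colors on all graphs. We do not prove it, even with randomization. For regular graphs with $\Delta$ near $\sqrt n$, our bound is still $\softO(\sqrt n)$. We also use more processors than~\cite{GHY26}. Section~\ref{sec:ov-gap} identifies the one step in Theorem~\ref{thm:rnc} that needs the additional color.

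\section{Technical overview}\label{sec:overview}
We use the recursion of~\cite{GHY26}. It deletes a set of vertices that meets all large neighborhoods, splits the remaining edges in two, colors both halves in parallel, and puts the deleted vertices back. These vertices return in polylogarithmically many independent sets, and no vertex has more than polylogarithmically many neighbors in one set. Our contribution is two ways of restoring such a set in polylogarithmic depth when the palette has spare colors.

\subsection{Completing a star by a matching}
Suppose each neighbor of a deleted vertex $s$ reserves $r$ of its missing colors for its edge to $s$. Coloring the star of $s$ is then a matching problem between neighbors and colors. Hall's condition may fail badly at first. We therefore move the reserved colors by exchanging colors on alternating paths.

An exchange moves at most two reserved colors, however long the path is. So the adjacency matrix of the matching problem changes by a signed sum of very small matrices, and we can choose the signs in NC to keep this sum small in operator norm. For polylogarithmic $r$, the final bipartite graph is a nearly regular expander and satisfies Hall's condition. This gives Theorem~\ref{thm:nc}.

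For Theorem~\ref{thm:main}, we delete $\softO(n/\Delta)$ vertices once, so that Theorem~\ref{thm:nc} colors the rest within the budget of $\Delta+1$. We then return them singly. The recursion of~\cite{GHY26} must keep exactly one spare color at every level, and it pays $\softO(\sqrt n)$ at the level where the degree is about $\sqrt n$. We pass through that level in polylogarithmic depth.

\subsection{Short fans}
With $\Delta+2$ colors, every vertex misses at least two. A Vizing fan can then be continued in two ways at each step, so the search for a repeated color ends within $\log_2 n$ steps. We obtain many disjoint structures of logarithmic size, which we call \emph{switches}. A switch has a center missing a color $a$ and two leaves missing a color $b$. An exchange on an $(a,b)$-path lets it color one more edge.

Exchanges can run simultaneously if their color pairs are equal or disjoint. A fixed matching of the palette may serve only a $1/\Delta$ fraction of the switches. This is the source of the factor $\Delta$ in~\cite{GHY26}.

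\subsection{Aligning colors without revealing the sample}
We choose two disjoint windows of colors, each indexed by bit strings. Center colors move in one window and leaf colors in the other. In stage $i$, the leaf side randomizes bit $i$ of each switch, and the center side copies that bit. After the last stage the two indices agree, so the pairs requested by the switches form a matching.

Copying can fail when one alternating path joins two centers that need opposite decisions. Losing a constant fraction in each stage would again cost a power of $\Delta$. We therefore copy only for a sparse sample of the switches. The danger is that paths in later stages depend on earlier exchanges, and might come to join sampled switches to each other. This does not happen. Each copied bit is fresh and fair, and we toss fair coins on all other paths. The exchanges in the center window then have the same distribution for every sample. Hence the far end of a path is sampled with just the sampling probability, in every stage.

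\subsection{The last color}\label{sec:ov-gap}
The alignment and the final exchange do not need the second spare color. It is used only to make fans short. With one spare color, a fan can have length $\Omega(\Delta)$. Such a fan typically uses colors from the windows, and the alignment destroys it. If only $\kappa$ neighbors of a center have a single spare color, fans have length $O(\kappa+\log n)$. This gives the second half of Theorem~\ref{thm:rnc}.

\subsection{Comparison with prior work}
\paragraph{Recursion and exchanges.}
Vertex deletion followed by star restoration is due to~\cite{GHY26}, and Theorem~\ref{thm:main} calls their single-star routine. Exchanging colors one bit at a time comes from Fineman and Mohammadi~\cite{FM26}; it was derandomized by scalar balancing in~\cite{GHY26}. Gajjala and Khan~\cite{GK26} also coordinate missing colors through a short list of color pairings and their averaging operators, for a different problem. We balance matrices, which lets us certify Hall's condition. Our signing routine is a matrix version of set balancing over small-bias spaces~\cite{NN93}.

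\paragraph{Fans and alignment.}
The two kinds of switch are short versions of the u-fans of Assadi et al.~\cite{ABBCSZ-R} and the nested fans of~\cite{GHY26}. Branching searches for recolorings appear in multi-step Vizing chains~\cite{Ber22} and in dynamic edge coloring~\cite{SK26}. The goal of concentrating u-fans on few color pairs is from~\cite{ABBCSZ-R,ABBCSZ-D}, where it is reached sequentially. Fixing bits toward a random destination recalls Valiant's routing scheme~\cite{Val82}. Here, however, the network depends on the earlier routing decisions, and the coupling that handles this is new as far as we know. Table~\ref{tab:bounds} lists the bounds.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lcc@{}}
\hline
Algorithm & Colors & Depth\\
\hline
Fineman--Mohammadi, rand. & $\Delta+1$ & $\softO(\Delta^2)$\\
Giliberti--Hajiaghayi--Yun, det. & $\Delta+1$ & $\softO(\min\{\Delta,\sqrt n\})$\\
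Theorem~\ref{thm:main}, det. & $\Delta+1$ & $\softO(\min\{\Delta,n/\Delta\})$\\
\hline
Berger--Rompel, Motwani--Naor--Naor, det. & $\Delta+\softO(\Delta^{1/2+\varepsilon})$ & $\log^{O(1)}n$\\
Theorem~\ref{thm:nc}, det. & $\Delta+\log^{O(1)}n$ & $\log^{O(1)}n$\\
\hline
Karloff--Shmoys, rand. & $\Delta+\softO(\sqrt\Delta)$ & $\log^{O(1)}n$\\
Theorem~\ref{thm:rnc}, rand. & $\Delta+2$ & $\log^{O(1)}n$\\
\hline
\end{tabular}
\caption{Parallel edge coloring with polynomially many processors.}
\label{tab:bounds}
\end{table}

\section{Preliminaries}\label{sec:prelim}
Throughout, $n$ is the order of the input graph and $L=\ceil{\log_2(n+2)}$. After adding isolated vertices, we may assume that $n$ exceeds any fixed constant. Palettes have the form $\{0,\dots,q-1\}$ with $q\le2n$. ``In NC'' means deterministically, in $L^{O(1)}$ depth, with $n^{O(1)}$ processors. Sorting, connected components, and iterated products of rational matrices are in NC.

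Partial colorings are always proper. We follow the terminology of~\cite{GHY26}. An uncolored edge is a \emph{blank}. Given an independent set $I$, its vertices are \emph{centers}, their edges are \emph{spokes}, and their neighbors are \emph{leaves}. The \emph{overlap} of $I$ is $\max_v|N(v)\cap I|$.

\paragraph{Flips and tokens.}
Fix two colors. The edges with these colors form a spanning subgraph whose components are paths, even cycles, and isolated vertices. To \emph{flip} a component is to exchange the two colors on it. Given a matching of the palette, any set of components of its pairs can be flipped at once.

A \emph{token} is a vertex together with a color missing there. It lies in the component of that vertex for the pair containing its color. Flipping this component changes the color of the token to the other color of the pair. Thus a token always names a missing color, and distinct tokens at a vertex keep distinct colors. We will repeatedly use that
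\begin{equation}\label{eq:two}
\text{every component contains at most two tokens.}
\end{equation}
Indeed, each end of a nontrivial path misses one color of the pair, an isolated vertex misses both, and all other vertices miss neither.

\begin{lemma}[Known parallel algorithms]\label{lem:known}
The following tasks are in NC.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item Finding a maximal independent set, and properly coloring the vertices of a graph of maximum degree $h$ with $h+1$ colors~\cite{Luby86}.
\item Splitting the edges of a graph of maximum degree $D_0$ into two graphs of maximum degrees at most $\floor{D_0/2}+1$ and $\ceil{D_0/2}$~\cite[Lemma 4.2]{GHY26}.
\item Finding a perfect matching in a bipartite graph that has one~\cite{CGGRT26}.
\item Completing a partial $q$-coloring of a graph of maximum degree at most $q-1\le n$ in which all blanks are incident to one vertex~\cite[Lemma 5.1]{GHY26}.
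\end{enumerate}
Moreover, a $(\Delta+1)$-edge coloring can be found deterministically in $\softO(\Delta)$ depth with polynomially many processors~\cite[Theorem 1]{GHY26}.
\end{lemma}

\paragraph{Balancing matrices.}
We write $\|A\|$ for the operator norm and $|A|$ for the entrywise absolute value. Let $A_1,\dots,A_N$ be symmetric rational matrices of dimension at most $n^4$ and total bit size polynomial in $n$. Suppose that $\|\sum_j|A_j|\|\le R$ and $\|\sum_jA_j^2\|\le V$. Lemma~\ref{lem:sign} finds, in NC, signs $\sigma_j\in\{-1,1\}$ with
\begin{equation}\label{eq:sign}
\Bigl\|\sum_j\sigma_jA_j\Bigr\|\le R/L^4+L^3\sqrt V.
\end{equation}
Several families with common signs are handled by placing them in diagonal blocks. A rectangular matrix $A$ is replaced by $\left(\begin{smallmatrix}0&A\\A^{\mathsf T}&0\end{smallmatrix}\right)$, which has the same norm. In that case $V$ must bound both $\|\sum_jA_jA_j^{\mathsf T}\|$ and $\|\sum_jA_j^{\mathsf T}A_j\|$.

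\section{The complete coloring algorithm}\label{sec:global}
The recursion has a parameter $K\ge1$, the number of spare colors. Put
\[
t=L^{10},\qquad \tau=3t,\qquad r=L^{14},\qquad K_0=r\tau.
\]
We use $K=K_0$ for Theorem~\ref{thm:nc} and $K=2$ for Theorem~\ref{thm:rnc}. The corresponding restoration routines are Algorithms~\ref{alg:match} and~\ref{alg:phase}.

\subsection{Algorithm}
\begin{algorithm}[H]
\caption{Coloring with $K$ spare colors}\label{alg:color}
\io{A graph $H$ of maximum degree $D$ and a palette of $D+K$ colors.}{A proper coloring of $E(H)$.}
\begin{steps}
\item If $H$ has no edges, return.
\item Apply Lemma~\ref{lem:delete} with $k=K+1$, obtaining $S$ and its classes.
\item If $H-S$ has edges, split them by Lemma~\ref{lem:known}(b) into graphs of maximum degrees $D_1,D_2$. Color these recursively and in parallel, on disjoint palettes of sizes $D_1+K$ and $D_2+K$.
\item For each class $I$ in turn, add $I$ with blank edges to the vertices already present. Run the restoration routine on the present graph with all $D+K$ colors.
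\end{steps}
\end{algorithm}

\subsection{Analysis}
The first lemma is a variant of the deletion step of~\cite{GHY26} in which the degree drops by a prescribed amount.

\begin{lemma}\label{lem:delete}
Given $H$ of maximum degree $D\ge1$ and an integer $k\ge1$, we can find in NC a set $S$ of $O(n(k+t)/D)$ vertices such that $H-S$ is edgeless or has maximum degree at most $D-k$. We also obtain a partition of $S$ into $O(k+t)$ independent classes of overlap at most $\tau$.
\end{lemma}
\begin{proof}
If $D<t$, take $S=V(H)$ and let the classes be those of a vertex coloring with $D+1$ colors. Otherwise choose $j$ with $t\le D/2^j<2t$. We halve all parts of a vertex partition $j$ times, starting from the single part $V(H)$. After $i$ rounds we maintain, for every vertex $v$ and part $U$,
\[
\bigl|\,|N(v)\cap U|-\deg(v)/2^i\,\bigr|\le\frac{2i}{L^2}\cdot\frac D{2^i}.
\]
Since $i\le L$, the right side is at most $D/2^{i+2}$.

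For one round, give each vertex $u$ a diagonal matrix indexed by the pairs $(v,U)$, with entry one if $u\in N(v)\cap U$ and zero otherwise. Apply~\eqref{eq:sign} with $R=V=2D/2^i$, and split each part by sign. As $D/2^i\ge L^{10}$, every signed sum is at most $(2/L^2)D/2^i$ in absolute value. The two new counts are half the old count plus or minus half this sum, so the invariant persists.

At the end, every vertex has at most $3t$ neighbors in each part. Every vertex of degree at least $D/2$ has at least $t/4$ neighbors in each part. Put $m=\ceil{4k/t}$, and let $S$ be the union of the $\min\{m,2^j\}$ smallest parts. Then $|S|\le mn/2^j=O(n(k+t)/D)$. If $m\ge2^j$, then $H-S$ is empty. Otherwise $4k<D$. In that case vertices of degree at least $D/2$ lose at least $k$ neighbors, and the others already have degree below $D-k$. Finally, color the vertices of each chosen part properly with $3t+1$ colors to obtain the classes.
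\end{proof}

\begin{proposition}\label{prop:rec}
Algorithm~\ref{alg:color} is correct and has recursion depth at most $L+1$. Besides NC computations, each call runs $O(K+t)$ restorations in sequence. Each restoration receives an independent set $I$ of overlap at most $\tau$, in a graph of maximum degree at most $q-K$, where $q$ is the palette size. Initially the blanks are exactly the spokes of $I$.
\end{proposition}
\begin{proof}
If $H-S$ has edges, its maximum degree $D_0$ is at most $D-K-1$. So
\[
(D_1+K)+(D_2+K)\le D_0+1+2K\le D+K,
\]
and the two palettes fit. Also $D_0\le D-2$ gives $D_1,D_2\le D/2$. The other claims follow from Lemma~\ref{lem:delete}, because each restoration leaves the present graph completely colored.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
Use Proposition~\ref{prop:rec} with $K=K_0=3L^{24}$ and Lemma~\ref{lem:match}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
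For $\Delta\le\sqrt n$, use the $\softO(\Delta)$ algorithm in Lemma~\ref{lem:known}. Otherwise apply Lemma~\ref{lem:delete} to the input graph $G$ with $k=K_0$. Either $G-S$ is edgeless, or Theorem~\ref{thm:nc} colors it with at most $(\Delta-K_0)+K_0$ colors. Return the $\softO(n/\Delta)$ vertices of $S$ one at a time, using Lemma~\ref{lem:known}(d) with $q=\Delta+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rnc}]
For $\Delta+2$ colors, use Proposition~\ref{prop:rec} with $K=2$ and Lemma~\ref{lem:restore} with $\kappa=0$. There are polynomially many restorations, so with high probability all finish in polylogarithmic depth.

For the second statement, apply Lemma~\ref{lem:delete} with $k=1$. The first statement colors $G-S$ with at most $\Delta+1$ colors. Restore the $O(t)$ classes in turn by Lemma~\ref{lem:restore} with $q=\Delta+1$. A vertex of degree $q-1$ in the present graph has degree $\Delta$ in $G$, so the hypothesis on $\kappa$ applies.
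\end{proof}

\section{Restoring stars by matchings}\label{sec:match}
In this section $H$ has maximum degree at most $q-K_0$. The set $I$ is independent with overlap at most $\tau$, and $H-I$ is completely colored. A leaf misses at least $r\tau$ colors, so it can give each of its spokes $r$ tokens of its own.

\subsection{Algorithm}
Let $Q$ be the largest power of two not exceeding $q$. A \emph{pass} is the following sequence of palette matchings. First match $c$ with $q-1-c$. Then, for each of the $\log_2Q$ bit positions, match the colors below $Q$ that differ only in that position. Let $\pi_1,\dots,\pi_T$ consist of $L+5$ passes, so that $T\le2L^2$. We regard $\pi_i$ as an involution that fixes unmatched colors.

Let $P_i$ be the average of the identity and the permutation matrix of $\pi_i$. Put $W_i=P_{i+1}\cdots P_T$, with $W_T$ the identity. Row $c$ of $W_i$ is the distribution that a token of color $c$ would reach if all flips after round $i$ were fair.

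For a center $s$ with $\ell_s$ leaves, define an $\ell_s\times q$ matrix $M_s^{(i)}$. Its row $y$ is the sum of the rows $W_i(c,\cdot)$, where $c$ ranges over the colors of the tokens of $sy$ after round $i$. All row sums equal $r$. The matrix $M_s^{(T)}$ is the zero-one matrix recording which colors each spoke has reserved.

Consider a token $x$ of a spoke $sy$, with color $c$ before round $i$. Define row vectors
\[
\mu_x=\frac{W_i(c,\cdot)+W_i(\pi_i(c),\cdot)}2=W_{i-1}(c,\cdot),\qquad
\delta_x=\frac{W_i(c,\cdot)-W_i(\pi_i(c),\cdot)}2,
\]
and let $e_x$ be the unit column vector of $y$. For a component $C$ of a pair of $\pi_i$, let $A_{C,s}$ be the sum of $e_x\delta_x$ over the tokens $x$ in $C$ that belong to spokes of $s$. If we flip exactly the components with $\sigma_C=-1$, then
\begin{equation}\label{eq:step}
M_s^{(i)}=M_s^{(i-1)}+\sum_C\sigma_CA_{C,s}.
\end{equation}

\begin{algorithm}[H]
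\caption{Restoration by matchings}\label{alg:match}
\io{$H$, $I$, and a coloring of $H-I$ as above.}{A proper $q$-coloring of $H$.}
\begin{steps}
\item Give every spoke $r$ tokens at its leaf, using distinct colors at each leaf.
\item For $i=1,\dots,T$, choose the signs in~\eqref{eq:step} by~\eqref{eq:sign} and flip accordingly. Use one block for each center $s$, containing $A_{C,s}$, and one scalar block for each column sum of $A_{C,s}$.
\item At every center, match the spokes to distinct colors of their tokens. Color them accordingly.
\end{steps}
\end{algorithm}

\subsection{Analysis}
\begin{lemma}\label{lem:mix}
Let $J$ be the all-ones matrix. For all $s$ and $0\le i\le T$, we have $\|M_s^{(i)}-(r/q)J\|\le r/4$. Moreover, every column sum of $M_s^{(i)}$ is within $r/4$ of $r\ell_s/q$.
\end{lemma}
\begin{proof}
At least one of $c$ and $q-1-c$ is below $Q$. With probability at least $1/2$, a pass of fair flips therefore ends in the uniform distribution on the first $Q$ colors, whatever the starting color. Each pass thus contracts total variation distance by a factor of at least two. Since every $P_i$ is doubly stochastic, each entry of $W_0$ is within $2^{-L-5}$ of $1/q$. As $\ell_s\le q\le2^{L+1}$, both errors are at most $r/16$ for $i=0$.

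Suppose the claim holds before round $i$, and write $M=M_s^{(i-1)}=\sum_xe_x\mu_x$. Its row sums are $r$ and its column sums are at most $2r$, so $\|M\|\le2r$. Entrywise, $|\delta_x|\le\mu_x$. Hence $\sum_C|A_{C,s}|\le M$ entrywise, and this sum has norm at most $2r$.

By~\eqref{eq:two}, each $A_{C,s}$ has at most two terms. Therefore
\[
\sum_CA_{C,s}A_{C,s}^{\mathsf T}\preceq2\sum_x\|\delta_x\|_2^2\,e_xe_x^{\mathsf T},
\qquad
\sum_CA_{C,s}^{\mathsf T}A_{C,s}\preceq2\sum_x\delta_x^{\mathsf T}\delta_x.
\]
Since $\|\delta_x\|_1\le1$, the first right side is diagonal with entries at most $2r$. The second is symmetric, and its absolute row sum at color $c$ is at most $2\sum_x\mu_x(c)\le4r$. In a scalar block, the entries have absolute value at most two and their absolute values sum to at most $2r$. Their squares thus sum to at most $4r$.

So~\eqref{eq:sign} applies with $R=2r$ and $V=4r$; the total dimension is $O(n^2)$. Each error grows in this round by at most $2r/L^4+2L^3\sqrt r=4r/L^4$. In all it stays below $r/16+8r/L^2\le r/4$.
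\end{proof}

\begin{lemma}\label{lem:match}
Algorithm~\ref{alg:match} colors $H$ properly and is in NC.
\end{lemma}
\begin{proof}
Fix a center and put $\ell=\ell_s\le q$. Let $e(X,Y)$ count the ones of $M_s^{(T)}$ in rows $X$ and columns $Y$. By Lemma~\ref{lem:mix},
\[
e(X,Y)\le\frac rq|X||Y|+\frac r4\sqrt{|X||Y|}.
\]
Suppose the ones in a set $X$ of rows occupy a set $Z$ of columns with $|Z|<|X|$. If $|X|\le q/2$, then $r|X|=e(X,Z)\le(r/2+r/4)|X|$, which is impossible.

If $|X|>q/2$, let $X'$ be the other rows and $Y$ the other columns. Then $|X'|\le q-|X|<|Y|$, and all ones in columns $Y$ lie in rows $X'$. The bound on column sums gives
\[
|Y|\Bigl(\frac{r\ell}q-\frac r4\Bigr)\le e(X',Y)\le|Y|\Bigl(\frac{r(\ell-|X|)}q+\frac r4\Bigr).
\]
Hence $|X|\le q/2$, a contradiction.

Hall's condition therefore holds. We add $q-\ell$ all-ones rows and find the matching by Lemma~\ref{lem:known}(c). The chosen colors are distinct at each center. At each leaf they belong to distinct tokens, so they are distinct and missing there. Finally, there are $T$ rounds, and all matrix entries are multiples of $2^{-T}$, so the algorithm is in NC.
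\end{proof}

\section{Short fans and switches}\label{sec:fans}
In this section and the next, $H$ has maximum degree at most $q-1$. The set $I$ is independent, has overlap at most $\tau$, and meets every blank. Each center has at most $\kappa$ neighbors of degree $q-1$. Put $\lambda=L+\kappa$, and let $d$ be the number of blanks.

A \emph{fan} at $s$ is a sequence $x_0,\dots,x_h$ of distinct leaves such that $sx_0$ is blank and the color of $sx_{i+1}$ is missing at $x_i$ for each $i<h$. \emph{Rotating} it gives each $sx_i$ with $i<h$ the color of $sx_{i+1}$, and makes $sx_h$ blank. The coloring stays proper, and the set of colors at $s$ is unchanged. Afterwards the reversed sequence is a fan with the same colors. Fans with disjoint leaves can be rotated together.

A \emph{switch} consists of a center $s$, a color $b$, and two distinct leaves $y,z$ that miss $b$, with $sy$ blank. We require that either $sz$ is blank too, or the switch comes with a fan from $y$ to $z$ that has at most $2\lambda$ leaves and no spoke of color $b$. In both cases, either of $sy,sz$ can be made blank without touching color $b$.

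\subsection{Algorithm}
Each leaf selects two missing colors as its \emph{marks}, or just one if its degree is $q-1$. A fan is \emph{short} if the color of each $sx_{i+1}$ is a mark of $x_i$, and at most $L$ of its leaves have two marks. A short fan has at most $\lambda$ leaves. We consider two kinds of \emph{candidate}.
\begin{itemize}[itemsep=2pt]
\item An \emph{exit} is a short fan together with a mark of its last leaf that is missing at its center.
\item A \emph{fork} is a pair of short fans at one center whose last leaves are distinct and have a common mark $b$. The fans must either be disjoint, or have a common prefix and be disjoint after it. One may be a prefix of the other.
\end{itemize}
Two candidates \emph{conflict} if they share a leaf, or if they are exits with the same center and the same final mark. We compute a maximal conflict-free family $\mathcal F$.

A short fan is determined by its blank, its length, and at most $L$ binary choices. So there are polynomially many candidates. They can be listed in NC, with pointer doubling across runs of leaves that have one mark. Lemma~\ref{lem:known}(a) then finds $\mathcal F$.

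\subsection{Analysis}
\begin{lemma}\label{lem:many}
We have $|\mathcal F|\ge d/(2\tau\lambda+1)$.
\end{lemma}
\begin{proof}
Let $U$ be the set of leaves used by $\mathcal F$, so $|U|\le2\lambda|\mathcal F|$. Fix a center $s$. Call a color \emph{blocked} if it is the color of a spoke from $s$ to $U$, or the final mark of an exit of $\mathcal F$ at $s$.

We claim that every blank $sx_0$ with $x_0\notin U$ starts a short fan that avoids $U$ and ends at a leaf with a blocked mark. Suppose not. Grow a tree from $x_0$ by repeatedly choosing a node whose tree path is a short fan, and one of its unexplored marks. Inductively that path avoids $U$, so the mark is not blocked. The mark is present at $s$, since otherwise we could add an exit to $\mathcal F$. Its spoke leads to a leaf $w\notin U$. If $w$ were already in the tree, its parent would be a different node with the same mark, and the two tree paths would form a fork that we could add to $\mathcal F$. So $w$ becomes a new child.

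When the process stops, every node with a short tree path has one child for each mark. Every maximal path from the root therefore passes through at least $L$ nodes with two children. The tree then has at least $2^L>n$ nodes, which is impossible. This proves the claim.

Next, suppose that two such fans, from different blanks at $s$, end with the same blocked mark. If they are disjoint, they form a fork. Otherwise let $w$ be the earliest leaf of the first fan that lies on the second. It is the start of neither fan, because only starting spokes are blank. The prefixes ending just before $w$ are disjoint, and both last leaves have the color of $sw$ as a mark. Again we have a fork avoiding $U$, contrary to maximality.

Thus the blanks at $s$ with leaves outside $U$ are no more numerous than the blocked colors. The total number of blanks at $s$ is then at most $|N(s)\cap U|$ plus the number of exits of $\mathcal F$ at $s$. Summing over $s$ gives $d\le\tau|U|+|\mathcal F|$.
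\end{proof}

\begin{lemma}\label{lem:switch}
Rotations within the leaves of a fork turn it into a switch on those leaves.
\end{lemma}
\begin{proof}
Let $x,x'$ be the last leaves and $b$ their common mark. If the fans are disjoint, rotate both. Now suppose they have a common prefix.

If some spoke $sw$ of the fork has color $b$, then $w\notin\{x,x'\}$, and we may assume that $w$ precedes $x$ on its fan. Rotate this fan only as far as $w$. Now $sw$ is blank and $w$ misses $b$. The rest of the fan leads from $w$ to $x$ and has no spoke of color $b$.

Otherwise rotate the fan ending at $x'$. Both $x$ and $x'$ still miss $b$, since no spoke received that color. Walk back from $x'$ to the last common leaf $v$, and then forward to $x$. The backward part is a fan by reversibility. If the forward part is nontrivial, $v$ still misses the color of its first spoke, because the rotation moved only colors of other spokes. So the whole walk is a fan from $x'$ to $x$, with no spoke of color $b$.
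\end{proof}

\section{Aligning the switches}\label{sec:align}
We keep the notation of Section~\ref{sec:fans}. Let $Q=2^j$ be the largest power of two not exceeding $\max\{1,q/(8\lambda)\}$. Let $\theta$ be the largest power of $1/2$ not exceeding $1/(8L)$, and put $p=\theta^2$.

\subsection{Algorithm}
\begin{algorithm}[H]
\caption{Randomized restoration: one phase, repeated while a blank remains}\label{alg:phase}
\io{A partial $q$-coloring of $H$ whose blanks all meet $I$.}{Another such coloring, with no more blanks.}
\begin{steps}
\item Compute $\mathcal F$. If at least half its members are exits, rotate them, color each last spoke with its final mark, and end the phase.
\item Turn the forks of $\mathcal F$ into switches, and assign tokens as below.
\item Draw the two windows. Keep only the eligible switches.
\item Put each eligible switch into a sample $\Sigma$ independently with probability $p$.
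\item For $i=1,\dots,j$, run stage $i$ on the leaf side and then on the center side.
\item For every $u\in\{0,1\}^j$, flip each component of $\{\alpha_u,\beta_u\}$ by an independent fair coin.
\item For each switch whose center token has the same color as one of its leaf tokens, choose such a leaf, make its spoke blank by rotating if necessary, and give the spoke that color.
\end{steps}
\end{algorithm}

\paragraph{Tokens.}
A switch has two \emph{leaf tokens}, of color $b$, at $y$ and $z$. A center with $g$ switches has at least $g$ blanks, so it misses at least $g+1$ colors $a_1,\dots,a_{g+1}$. We give its $i$th switch a \emph{center token} of color $a=a_i$ for every $i$, or of color $a=a_{i+1}$ for every $i$. Under one of these two assignments, at least half the switches have $a\ne b$. We use that assignment and keep only those switches.

\paragraph{Windows.}
Choose $2Q$ distinct colors $\alpha_u,\beta_u$, for $u\in\{0,1\}^j$, uniformly at random. The $\alpha_u$ form the \emph{center window} and the $\beta_u$ form the \emph{leaf window}. We call $u$ the \emph{index} of these colors. A switch is \emph{eligible} if $a$ is in the center window, $b$ is in the leaf window, and the colors of its fan, if it has one, lie outside both. In stage $i$, each window is matched by pairing the indices that differ only in bit $i$.

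\paragraph{The leaf side.}
Initially all eligible switches are \emph{intact}. A stage begins by independently removing this status from each intact switch with probability $\theta$. Call two intact switches adjacent if one component of a leaf-window pair contains a leaf token of each. The connected components of this adjacency relation are \emph{groups}. Each group draws a fresh fair bit. If it is one, we flip all components containing leaf tokens of that group.

The two leaf tokens of an intact switch thus always have equal colors. Nothing on the leaf side depends on $\Sigma$.

\paragraph{The center side.}
A switch in $\Sigma$ is a \emph{leader} of the stage if all of the following hold:
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item it is still intact;
\item no other switch in its group is in $\Sigma$;
\item no other switch in $\Sigma$ has its center token in the same component of a center-window pair.
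\end{enumerate}
We flip the component of a leader's center token exactly when this makes bit $i$ of its index agree with bit $i$ of the leader's new leaf index. Every other component of a center-window pair is flipped by an independent fair coin.

\subsection{Analysis}
For the next two lemmas, condition on everything up to and including Step~3.

\begin{lemma}[The sample stays hidden]\label{lem:hide}
The sequence of center-side flips is independent of $\Sigma$.
\end{lemma}
\begin{proof}
Condition on $\Sigma$, on all stages before $i$, and on which switches remain intact in stage $i$. This determines the groups, the center-window components, and the leaders. The decision to flip a leader's component is the fresh bit of its group plus a known constant, modulo two. By (ii) and (iii), different leaders have different groups and different components. All other components use their own fresh coins. So the vector of center-side decisions in stage $i$ is conditionally uniform.

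Leaf-side flips do not change the edges whose colors lie in the center window. Hence the list of center-window components in stage $i$ is a function of the earlier center-side decisions alone. By induction on $i$, for every value of $\Sigma$ these decisions have the same law as if all components had been flipped by independent fair coins.
\end{proof}

Call a switch \emph{aligned} if, after Step~5, its center token has color $\alpha_u$ and both its leaf tokens have color $\beta_u$, for some $u$.

\begin{lemma}\label{lem:align}
Each eligible switch is aligned with probability at least $p/2$.
\end{lemma}
\begin{proof}
Fix a switch $f$ and condition on $f\in\Sigma$. Stage $i$ changes only bit $i$ of any index. So $f$ is aligned if it is a leader in every stage. We bound the probability of each way in which it can first fail in stage $i$.

It loses its intact status in this stage with probability at most $\theta$.

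By~\eqref{eq:two}, the adjacency relation on switches intact at the start of the stage has maximum degree two. The switch at distance $h$ from $f$ in a given direction is reached in that direction only if $h$ switches besides $f$ stay intact. The expected number of other switches in the group of $f$ is therefore at most $2\sum_{h\ge1}(1-\theta)^h\le2/\theta$. The leaf side is independent of $\Sigma$, so (ii) fails with probability at most $2p/\theta=2\theta$.

By~\eqref{eq:two}, at most one other eligible switch has its center token in the component of the center token of $f$. The earlier center-side flips determine that switch. By Lemma~\ref{lem:hide} they are independent of $\Sigma$, so it is sampled with probability $p\le\theta$.

A union bound over the $j\le L$ stages gives failure probability at most $4\theta L\le1/2$.
\end{proof}

\begin{lemma}\label{lem:restore}
A phase of Algorithm~\ref{alg:phase} has polylogarithmic depth and keeps the coloring proper. It reduces the number of blanks by $\Omega(d/(\tau\lambda^3L^2))$ in expectation. With probability $1-n^{-c}$, for any fixed $c$, the coloring is complete after $O(\tau\lambda^3L^3)$ phases.
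\end{lemma}
\begin{proof}
Exits in $\mathcal F$ have disjoint leaves, and those at one center have distinct final marks. So Step~1 is proper, and when it ends the phase it fills at least $|\mathcal F|/2$ blanks.

Otherwise Step~2 keeps at least $|\mathcal F|/4$ switches with disjoint leaves. Steps~5 and~6 only flip components, and only in window colors. The fan of an eligible switch has no such color, so it is still a fan in Step~7. Rotating it leaves all token colors missing. Center tokens at one vertex have distinct colors, so the spokes filled in Step~7 are compatible. Blanks move only along spokes, and their number never increases.

We now estimate the progress. A switch has $a$ and $b$ in the correct windows with probability at least $(Q/q)^2\ge1/(16\lambda)^2$. Its fan has at most $2\lambda$ colors, all different from $a$ and $b$. If $Q=1$, they are then outside the windows. If $Q>1$, each lies in a window with conditional probability $(2Q-2)/(q-2)\le2Q/q\le1/(4\lambda)$. So the switch is eligible with probability at least $1/(512\lambda^2)$. It is then aligned with probability at least $p/2=\Omega(1/L^2)$, by Lemma~\ref{lem:align}.

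The three tokens of an aligned switch have colors in one pair $\{\alpha_u,\beta_u\}$. By~\eqref{eq:two}, some leaf token lies in a different component from the center token. In Step~6 these two tokens receive the same color with probability $1/2$, and then Step~7 fills a blank. Together with Lemma~\ref{lem:many}, this proves the expected decrease.

The estimate holds from every starting coloring. Since $d\le n^2$, the expected number of blanks falls below $n^{-c}$ within $O(\tau\lambda^3L^3)$ phases, and Markov's inequality finishes the count. A phase consists of the NC computation of $\mathcal F$, a random ordering of the palette, and $O(L)$ computations of connected components.
\end{proof}

\section{Balancing matrices in NC}\label{sec:balance}
It remains to prove~\eqref{eq:sign}. Let $A_1,\dots,A_N$ be as in Section~\ref{sec:prelim}, with dimension $m\le n^4$. Write $S_\sigma=\sum_j\sigma_jA_j$.

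\subsection{Algorithm}
Put $h=\ceil{L/\log_2L}$ and $\varepsilon=1/(mL^{8h})$. Then $n\le L^h\le L2^L$, so $1/\varepsilon$ is polynomial in $n$.

A list of sign vectors is \emph{$\varepsilon$-biased} if every product of a nonempty set of coordinates has average at most $\varepsilon$ in absolute value. Such a list, of size polynomial in $N/\varepsilon$, can be constructed in NC~\cite{NN93,AGHP92}. We compute $\tr S_\sigma^{2h}$ exactly for each vector on the list, and return one that minimizes it.

\subsection{Analysis}
\begin{lemma}\label{lem:sign}
The algorithm is in NC, and its output satisfies~\eqref{eq:sign}.
\end{lemma}
\begin{proof}
The algorithm evaluates polynomially many matrix powers, so it is in NC. For independent fair signs, the matrix Khintchine inequality~\cite{Buch01,MJCFT14} states that
\[
\E\tr S_\sigma^{2h}\le(2h-1)^h\,\tr\Bigl(\sum_jA_j^2\Bigr)^h\le m(2hV)^h.
\]
Expand the trace as
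\[
\tr S_\sigma^{2h}=\sum_{j_1,\dots,j_{2h}}\sigma_{j_1}\cdots\sigma_{j_{2h}}\tr(A_{j_1}\cdots A_{j_{2h}}).
\]
Passing from independent signs to the list changes the mean of each sign product by at most $\varepsilon$. Also, $|\tr(A_{j_1}\cdots A_{j_{2h}})|\le\tr(|A_{j_1}|\cdots|A_{j_{2h}}|)$. The mean of the trace therefore changes by at most
\[
\varepsilon\tr\Bigl(\sum_j|A_j|\Bigr)^{2h}\le\varepsilon mR^{2h}=(R/L^4)^{2h}.
\]
The returned vector does at least as well as the average, so
\[
\|S_\sigma\|\le(\tr S_\sigma^{2h})^{1/(2h)}\le m^{1/(2h)}\sqrt{2hV}+R/L^4.
\]
Finally, $m^{1/(2h)}\le n^{2/h}\le L^2$ and $\sqrt{2h}\le L$.
\end{proof}

\section*{AI use statement.}
The arguments and text of this paper were produced by an AI system. They have not been independently refereed.

\end{document}
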